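\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}{Problem}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cX}{\mathcal X}
\newcommand{\cM}{\mathcal M}
\newcommand{\eps}{\varepsilon}

\title{On the density of packings of $\Z^n$ by Lee spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Golomb and Welch conjectured that Lee spheres of radius $r\ge2$ never tile $\Z^n$ for $n\ge3$, and they supported this by comparing large Lee spheres with cross-polytopes. Their conjecture has recently been proved, but it remains unknown how much of the space Lee spheres can fill. We prove that every packing of $\Z^n$ by Lee spheres with $r/n\to\infty$, and every translative packing of $\R^n$ by cross-polytopes, has density at most $(\kappa+o(1))^n$, where $\kappa=\sqrt2\,e/\pi^{3/2}=0.6903\ldots$. This improves the earlier bounds by an exponential factor. The same bound holds for the unit ball of every $n$-dimensional subspace of $\ell_1$, there is an analogue for $\ell_p$ with $1\le p\le2$, and simplices have translative packing density at most $(\kappa/2+o(1))^n$. We also show that the Elias bound for Lee codes is exponentially far from the truth for every alphabet and every nontrivial relative distance. All of this follows from one resampling theorem, which applies to every distance of negative type.
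\end{abstract}

\noindent\textbf{Keywords:} Lee code; Golomb--Welch conjecture; packing density; cross-polytope; Elias bound.

\noindent\textbf{MSC:} 52C17, 11H31, 94B65.

\section{Introduction}\label{sec:intro}

In their paper on perfect codes in the Lee metric, Golomb and Welch \cite{GW} asked whether Lee spheres can fill the space. For large radius they answered the question by passing to a continuous one, namely how densely cross-polytopes can be packed. The present paper is about this density.

We begin with the notation. The \emph{Lee distance} on $\Z^n$ is $d_L(x,y)=\sum_i|x_i-y_i|$. On $\Z_m^n$ it is the sum of the distances on the $m$-cycle. The \emph{Lee sphere} of radius $r$ is
\[
S(n,r)=\{x\in\Z^n: d_L(x,0)\le r\}.
\]
Its translates by the points of a code $C\subseteq\Z^n$ are disjoint exactly when $C$ has minimum distance at least $2r+1$. Write $\Delta(C)$ for the upper density of $C$, that is, the upper limit of the number of its points per unit volume in large cubes. The \emph{packing density} of the Lee sphere is
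\[
\delta(n,r)=|S(n,r)|\cdot\sup\{\Delta(C): C\subseteq \Z^n \text{ has minimum distance at least }2r+1\}.
\]
For a convex body $K\subset\R^n$, let $\delta(K)$ be the supremum of the densities of its packings by translates. Let $B_p^n$ be the unit ball of $\ell_p^n$, so that $B_1^n$ is the cross-polytope. For fixed $n$ we have $\delta(n,r)\to\delta(B_1^n)$ as $r\to\infty$.

The Golomb--Welch conjecture says that $S(n,r)$ does not tile $\Z^n$ when $n\ge3$ and $r\ge2$. Post \cite{Post}, Lepist\"o \cite{Lep} and Horak and Kim \cite{HK} treated large radii. Zhang and Zhou \cite{ZZ} used group rings to exclude lattice tilings of radius $2$ and $3$ in infinitely many dimensions, and Leung and Zhou \cite{LZ} completed the lattice case of radius $2$. The whole conjecture was proved in 2026 by Chen, Huang and Luo.

\begin{theorem}[\cite{CHL1,CHL2}]
If $n\ge3$ and $r\ge2$, then $\delta(n,r)<1$.
\end{theorem}

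The gap in this statement comes from compactness and is not explicit. What is left of the question of Golomb and Welch is therefore quantitative.

\begin{problem}\label{prob}
Determine the order of growth of $\delta(n,r)$ and of $\delta(B_1^n)$.
\end{problem}

A greedy packing gives $\delta(B_1^n)\ge2^{-n}$. The upper bounds that we know from the geometric literature are those of Rankin \cite{Ran} and of Fejes T\'oth, Fodor and V\'igh \cite{FFV}, the latter valid for rotated copies as well; see also the discussion in \cite{SSSZ}. They have the form $c^n$ with $c>0.82$. The Elias argument of coding theory \cite{Ber,Ast,Lep} does better. In its entropy form (see \cite{Pir} and Section~\ref{sec:linear}), applied to the logistic distribution, it gives $c=2/e=0.7357\ldots$.

Much more is known for Euclidean balls. Blichfeldt's bound $2^{-n/2}$, which is the Euclidean version of the Elias argument, was improved by Kabatiansky and Levenshtein \cite{KL} to about $2^{-0.599n}$. In 2026 OpenAI \cite{OA} obtained $(\sqrt{e/2\pi}+o(1))^n$, about $2^{-0.604n}$, and showed that this is the limit of the method of Cohn and Elkies \cite{CE}. These results rely on rotational symmetry. Passing to the inscribed ball transfers them to the cross-polytope, but only with $c>0.86$.

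Our main result removes the need for rotational symmetry. We call a function $\psi$ on $\cX\times\cX$ a \emph{kernel of negative type} if $\psi(x,y)=\|\Phi(x)-\Phi(y)\|^2$ for some map $\Phi$ from $\cX$ to a real Hilbert space.

\begin{theorem}\label{th:main}
For every $\eps>0$ there is an $n_0$ with the following property. Let $n\ge n_0$ and $1\le p\le2$, and let $\|\cdot\|$ be a norm on $\R^n$ such that $\|x-y\|^p$ is of negative type. Put $\cM=(\E\|Y\|^p)^{1/p}$, where $Y$ is a standard Gaussian vector. If any two distinct points of $C\subset\R^n$ are at distance at least $d$, then
\[
\Delta(C)\le\left(\frac{(1+\eps)\,\cM}{\pi d}\right)^n.
\]
\end{theorem}

For the Lee distance this reads as follows.

\begin{theorem}\label{th:lee}
Let $\kappa=\sqrt2\,e/\pi^{3/2}=0.69037\ldots$. As $n\to\infty$, uniformly in $r\ge1$,
\begin{equation}\label{eq:lee}
\delta(n,r)\le|S(n,r)|\left(\frac{(\sqrt2+o(1))\,n}{\pi^{3/2}(2r+1)}\right)^n.
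\end{equation}
In particular $\delta(n,r)\le(\kappa+o(1))^n$ whenever $r/n\to\infty$. Moreover $\delta(B_1^n)\le(\kappa+o(1))^n$.
\end{theorem}

The cross-polytope plays no special role. In Corollary~\ref{co:lp} we prove the same bound for the unit ball of every $n$-dimensional subspace of $\ell_1^N$, with $N$ arbitrary, together with a bound for subspaces of $\ell_p^N$. At $p=2$ it coincides with the bound of \cite{OA}, so that case is not new. In Corollary~\ref{co:simplex} we deduce that simplices have $\delta\le(0.3452+o(1))^n$. Finally, Theorem~\ref{th:elias} improves the Elias bound for Lee codes by an exponential factor, over $\Z$ and over every $\Z_m$, at every nontrivial relative distance. We do not solve Problem~\ref{prob}: the correct base for the cross-polytope is left somewhere between $1/2$ and $\kappa$.

The idea of replacing the random choice in the Elias argument by the ``pretty good measurement'' of quantum information theory \cite{HW} is due to Alrabiah and Guruswami \cite{AG}, who used it for binary codes. Our counting of dimensions is the usual proof of the strong converse for quantum channels \cite{Win}. What we add is a family of Gaussian operators, indexed by rational functions, whose measurement can be compared with Gaussian noise for all test functions at once. This comparison is what makes the distance irrelevant. No result of \cite{AG} or \cite{OA} is used in the proofs, and no knowledge of quantum theory is assumed.

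Section~\ref{sec:pre} collects facts on packings and on Gaussian operators. In Section~\ref{sec:resample} we prove the resampling theorem. Section~\ref{sec:large} contains the proofs of Theorems~\ref{th:main} and~\ref{th:lee} and their consequences. Section~\ref{sec:linear} deals with radii proportional to $n$ and with finite alphabets. Section~\ref{sec:conclusion} lists some open questions.

\section{Preliminaries}\label{sec:pre}

\subsection{Packings and kernels of negative type}

It suffices to bound the density of periodic codes. Indeed, given a code in $\Z^n$ or $\R^n$, take its part inside a large cube and repeat it periodically, leaving a corridor of fixed width between the copies. This keeps the minimum distance and loses arbitrarily little density. In $\R^n$ we may also assume that the period is an integer and that all coordinates are rational, at the price of an arbitrarily small decrease of the minimum distance.

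Kernels of negative type are closed under nonnegative linear combinations and under composition with maps. By a theorem of Schoenberg \cite{Sch}, $|x-y|^p$ is of negative type on $\R$ for $0<p\le2$. Hence so is $\|x-y\|^p$ on every subspace of $\ell_p^N$, and so is the Lee distance on $\Z^n$. The Lee distance on $\Z_m^n$ is of negative type as well. For $n=1$ this follows from
\[
d_L(x,y)=\frac12\int_0^m\big(1_{J_t}(x)-1_{J_t}(y)\big)^2\,dt,
\]
where $J_t$ is the arc $[t,t+m/2)$ of $\R/m\Z$, and the general case follows by summation.

\subsection{Gaussian operators}

All logarithms are natural. If $K$ is a positive operator of trace one with eigenvalues $\lambda_k$, its \emph{entropy} is $\Ent(K)=-\sum_k\lambda_k\log\lambda_k$. We need one nontrivial inequality.

\begin{lemma}[Wigner and Yanase \cite{WY}; see also \cite{Lieb}]\label{lm:wy}
Let $F$ be a bounded self-adjoint operator on a separable Hilbert space. Then $A\mapsto\Tr(A^{1/2}FA^{1/2}F)$ is concave on the cone of positive trace class operators.
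\end{lemma}

(The general case follows from the finite-dimensional one by compression, since $A\mapsto A^{1/2}$ is continuous from the trace norm to the Hilbert--Schmidt norm.)

Let $U$ and $V$ be real positive definite $N\times N$ matrices, and let $\gamma_U$ be the density of the centred Gaussian law with covariance $U$. Let $G_{U,V}$ be the integral operator on $L^2(\R^N)$ with kernel
\[
G_{U,V}(q,q')=\gamma_U\Big(\frac{q+q'}2\Big)\exp\Big(-\frac12(q-q')^TV(q-q')\Big).
\]
For $a\ge1/2$ put
\begin{equation}\label{eq:g}
g(a)=\big(a+\tfrac12\big)\log\big(a+\tfrac12\big)-\big(a-\tfrac12\big)\log\big(a-\tfrac12\big)=1+\int_0^{1/2}\log(a^2-u^2)\,du.
\end{equation}
The next lemma is standard. We include its proof to fix the constants.

\begin{lemma}\label{lm:gauss}
Suppose that $V^{1/2}UV^{1/2}$ has the eigenvalues $a_1^2,\dots,a_N^2$, with all $a_j\ge1/2$.
\begin{enumerate}[label=(\alph*)]
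\item $G_{U,V}$ is positive, has trace one and has entropy $\sum_jg(a_j)$.
\item Suppose that $U=V=D=\operatorname{diag}(a_j)$, and put $\widetilde D=(D^2-\frac14)^{1/2}$. Then $G_{D,D}^{1/2}$ has a real symmetric kernel. The square of this kernel is the density of a centred Gaussian pair $(q,q')$ in which $q$ and $q'$ have covariance $D$ and $\E\,q\,q'^T=\widetilde D$.
\end{enumerate}
\end{lemma}
\begin{proof}
An invertible linear change of variable $q\mapsto Eq$ gives a unitary equivalence that replaces $(U,V)$ by $(E^{-1}UE^{-T},E^TVE)$. Take $E=V^{-1/2}OD^{1/2}$, where $D=\operatorname{diag}(a_j)$ and $O$ is an orthogonal matrix with $O^TV^{1/2}UV^{1/2}O=D^2$. Then both matrices become $D$. Since $G_{D,D}$ is a tensor product, we may assume that $N=1$ and $U=V=a$.

Put $t=(a-\frac12)/(a+\frac12)$. Mehler's formula for the orthonormal Hermite functions $h_k$ says that
\[
G_{a,a}(q,q')=(1-t)\sum_{k\ge0}t^kh_k(q)h_k(q').
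\]
So the eigenvalues are $(1-t)t^k$, and (a) follows. Replacing $t$ by $\sqrt t$ shows that $G_{a,a}^{1/2}$ is a multiple of $G_{a',a'}$, where $a'=a+\sqrt{a^2-1/4}$. The square of its kernel has integral $\Tr G_{a,a}=1$. Under this density, $(q+q')/2$ and $q-q'$ are independent centred Gaussian variables with variances $a'/2$ and $1/(2a')$. As $1/(4a')=a-\sqrt{a^2-1/4}$, both $q$ and $q'$ have variance $a$, and their covariance is $\sqrt{a^2-1/4}$.
\end{proof}

\section{A resampling theorem}\label{sec:resample}

We first describe the plan. Let $X$ be a random point of a translate of the code, and suppose that the translate is itself random, in such a way that the overall law of $X$ is known. We want a second point $\widetilde X$ of the same translate that is close to $X$ on average, but is almost never equal to $X$. The minimum distance is then at most the average distance, up to a small error.

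In the Elias argument $\widetilde X$ is an independent copy of $X$ in the same translate. One can also observe $X$ through some noise and draw $\widetilde X$ from the posterior law. This brings $\widetilde X$ closer to $X$, and the two points still differ as long as the observation carries less information than $X$ does. With Gaussian noise, correlation $\theta$ costs $I=-\frac12\log(1-\theta)$ units of information per coordinate, so that $(1-\theta)e^{2I}=1$, and nothing is gained. We shall replace the densities of the noise by noncommuting operators. This lowers $(1-\theta)e^{2I}$ to almost $e/\pi$.

\subsection{Admissible pairs}

Choose real numbers
\[
\tfrac12=a_1<b_1<a_2<b_2<\dots<a_N<b_N,\qquad\text{and put}\quad R(z)=\prod_{j=1}^N\frac{a_j^2-z}{b_j^2-z}.
\]
Define
\begin{equation}\label{eq:adm}
\theta=1-\frac2\pi\int_0^{1/2}\frac{R(u^2)}{\sqrt{1/4-u^2}}\,du,\qquad I=-\int_0^{1/2}\log R(u^2)\,du.
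\end{equation}
A pair $(\theta,I)$ obtained in this way is called \emph{admissible}. Since $0<R<1$ on $[0,1/4)$, we have $0<\theta<1$ and $I>0$. We shall use the elementary integral
\begin{equation}\label{eq:arcsine}
\frac2\pi\int_0^{1/2}\frac{du}{(b^2-u^2)\sqrt{1/4-u^2}}=\frac1{b\sqrt{b^2-1/4}}\qquad(b>1/2).
\end{equation}

\begin{lemma}\label{lm:pairs}
\begin{enumerate}[label=(\alph*)]
\item For each $\theta\in(0,1)$ there is an admissible pair $(\theta,I)$, with $I=O(\theta^2\log(1/\theta))$ as $\theta\to0$.
\item The infimum of $(1-\theta)e^{2I}$ over all admissible pairs is $e/\pi$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Take $N=1$. By \eqref{eq:arcsine} and \eqref{eq:g}, $\theta=\sqrt{1-1/(4b_1^2)}$ and $I=g(b_1)$. As $\theta\to0$ we have $b_1-\frac12\sim\theta^2/4$.

(b) Take $a_j^2=\frac14+\tan^2\frac{(j-1)\pi}{2N}$ and $b_j^2=\frac14+\tan^2\frac{(2j-1)\pi}{4N}$, and write $w=\sqrt{1/4-z}$. The function
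\[
f_N(w)=w\,\frac{(1+w)^{2N}-(1-w)^{2N}}{(1+w)^{2N}+(1-w)^{2N}}=w\tanh(2N\operatorname{artanh}w)
\]
is a quotient of two polynomials of degree $N$ in $z$. It has the same zeros and poles as $R$, and it tends to $2N$ at infinity. Hence $R(z)=f_N(w)/(2N)$. On $(0,1/2]$ the functions $f_N(w)$ increase to $w$, and $\log f_1$ is integrable. By monotone convergence and \eqref{eq:g} with $a=1/2$, as $N\to\infty$,
\[
2N(1-\theta)\to\frac2\pi\int_0^{1/2}du=\frac1\pi,\qquad 2I-\log(2N)\to-\int_0^{1/2}\log\big(\tfrac14-u^2\big)\,du=1.
\]
So $(1-\theta)e^{2I}\to e/\pi$. Conversely, Jensen's inequality for the probability measure $2\,du$ on $[0,1/2]$ gives, for every admissible pair,
\[
\log(1-\theta)\ge2\int_0^{1/2}\log\frac{R(u^2)}{\pi\sqrt{1/4-u^2}}\,du=-2I-\log\pi+1.\qedhere
\]
\end{proof}

In the rest of the paper, $(Y,Y')$ is a pair of standard Gaussian vectors in $\R^n$ with correlation $\theta$. This means that $Y'=\theta Y+\sqrt{1-\theta^2}\,Y''$, with $Y''$ an independent copy of $Y$.

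\begin{lemma}\label{lm:channel}
Let $(\theta,I)$ be admissible and let $n\ge1$. There are a separable Hilbert space, positive operators $K_y$ $(y\in\R^n)$ of trace one that depend continuously on $y$, and a bounded self-adjoint operator $F_\beta$ for each bounded measurable $\beta:\R^n\to\R$, with the following properties.
\begin{enumerate}[label=(\alph*)]
\item Each $K_y$ is unitarily equivalent to $\Gamma_0^{\otimes n}$, and $\overline K:=\E K_Y$ equals $\Gamma_1^{\otimes n}$. Here $\Gamma_0$ and $\Gamma_1$ do not depend on $n$, they have finite entropy, and $\Ent(\Gamma_1)-\Ent(\Gamma_0)=I$.
\item $\E\big[\beta(Y)\Tr(K_YF_\beta)\big]=\E\,\beta(Y)\beta(Y')$.
\item $\Tr\big(\overline K^{1/2}F_\beta\,\overline K^{1/2}F_\beta\big)=\E\,\beta(Y)\beta(Y')$.
\end{enumerate}
\end{lemma}
\begin{proof}
Because the $a_j$ and the $b_j$ interlace, $R$ has a partial fraction expansion
\[
R(z)=1-\sum_{j=1}^N\frac{c_j}{b_j^2-z}\qquad\text{with all }c_j>0.
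\]
Put $D=\operatorname{diag}(b_j)$ and $\widetilde D=(D^2-\frac14)^{1/2}$. Let $v$ be the vector with entries $\sqrt{c_j/b_j}$, and put $U=D-vv^T$ and $\zeta=\widetilde D^{-1}v$. The matrix $D^{1/2}UD^{1/2}$ is a rank one perturbation of $D^2$, so
\[
\det\big(D^{1/2}UD^{1/2}-z\big)=R(z)\det(D^2-z)=\prod_j(a_j^2-z).
\]
Thus $U$ is positive definite, and Lemma~\ref{lm:gauss} applies to $\Gamma_0=G_{U,D}$ and to $\Gamma_1=G_{D,D}$. By \eqref{eq:g}, their entropies differ by $\sum_j(g(b_j)-g(a_j))=I$. By \eqref{eq:arcsine} and $R(1/4)=0$,
\begin{equation}\label{eq:zeta}
\zeta^Tv=\zeta^T\widetilde D\zeta=\sum_j\frac{c_j}{b_j\sqrt{b_j^2-1/4}}=\theta,\qquad\quad \zeta^TD\zeta=\sum_j\frac{c_j}{b_j^2-1/4}=1.
\end{equation}

For $n=1$, let $K_y$ have the kernel $G_{U,D}(q-yv,q'-yv)$. It is a conjugate of $\Gamma_0$ by a translation. Averaging over $Y$ changes $U$ into $U+vv^T=D$, so $\E K_Y=\Gamma_1$. For general $n$ put $K_y=K_{y_1}\otimes\dots\otimes K_{y_n}$ on $L^2((\R^N)^n)$. This proves (a).

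For $q=(q_1,\dots,q_n)\in(\R^N)^n$ put $L(q)=(\zeta^Tq_1,\dots,\zeta^Tq_n)$, and let $F_\beta$ be multiplication by $\beta\circ L$. The diagonal of the kernel of $K_y$ is the density of independent Gaussian vectors $q_i$ with mean $y_iv$ and covariance $U$. So the left side of (b) is $\E\,\beta(Y)\beta(L(q))$, where $q$ has this law given $Y$. By \eqref{eq:zeta}, $(Y,L(q))$ has the same law as $(Y,Y')$, and (b) follows.

The left side of (c) is $\E\,\beta(L(q))\beta(L(q'))$, where the density of $(q,q')$ is the square of the kernel of $\overline K^{1/2}$. By Lemma~\ref{lm:gauss}(b) and \eqref{eq:zeta}, $(L(q),L(q'))$ also has the law of $(Y,Y')$.
\end{proof}

\subsection{Resampling}

\begin{theorem}\label{th:resample}
Let $(\theta,I)$ be admissible and let $\eps>0$. There is a sequence $\eta_n\to0$, depending only on $(\theta,I)$ and $\eps$, for which the following holds.

Let $T$ be a measurable map from $\R^n$ to a countable set $\cX$, and put $X=T(Y)$. Let $\tau$ be a random variable with finitely many values, having an arbitrary joint law with $Y$, and put $\mu_t(x)=\Pb(X=x\mid\tau=t)$. Then one can adjoin a random element $\widetilde X$ to the pair $(\tau,X)$ so that:
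\begin{enumerate}[label=(\roman*)]
\item given $\tau=t$, the law of $\widetilde X$ is $\mu_t$;
\item $\E\,\psi(X,\widetilde X)\le\E\,\psi(T(Y),T(Y'))$ for every kernel $\psi$ of negative type on $\cX$;
\item $\Pb(\widetilde X=X)\le\Pb\big(\mu_\tau(X)>e^{-n(I+\eps)}\big)+\eta_n$.
\end{enumerate}
\end{theorem}
\begin{proof}
Take the operators of Lemma~\ref{lm:channel}, and discard the values of $\tau$ that have probability zero. Put
\[
A_{t,x}=\E\big[K_Y1_{X=x}\mid\tau=t\big],\qquad A_t=\sum_xA_{t,x}.
\]
These are positive operators with $\Tr A_{t,x}=\mu_t(x)$ and $\E A_\tau=\overline K$. Let $P_t$ be the projection onto the closure of the range of $A_t$. Since $0\le A_{t,x}\le A_t$, there is a unique operator $M_{t,x}$ such that
\[
0\le M_{t,x}\le P_t,\qquad A_t^{1/2}M_{t,x}A_t^{1/2}=A_{t,x}.
\]
By uniqueness, $\sum_xM_{t,x}=P_t$ in the strong topology. For bounded self-adjoint operators define
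\[
\langle F,F'\rangle_t=\Tr\big(A_t^{1/2}FA_t^{1/2}F'\big).
\]
This is the Hilbert--Schmidt product of $A_t^{1/4}FA_t^{1/4}$ and $A_t^{1/4}F'A_t^{1/4}$, so it is a positive semidefinite symmetric bilinear form. Now set
\[
\Pb(X=x,\ \widetilde X=x'\mid\tau=t)=\langle M_{t,x},M_{t,x'}\rangle_t=\Tr(A_{t,x}M_{t,x'}).
\]
These numbers are nonnegative and symmetric in $x$ and $x'$. Their sum over $x'$ is $\Tr(A_{t,x}P_t)=\mu_t(x)$. So they define a joint law, and (i) holds.

\medskip
\textbf{Proof of (ii).} Let $\varphi:\cX\to\R$ be bounded. Put $\beta=\varphi\circ T$ and $M_{t,\varphi}=\sum_x\varphi(x)M_{t,x}$. By positivity of the form,
\[
\E\big[\varphi(X)\varphi(\widetilde X)\mid\tau=t\big]=\langle M_{t,\varphi},M_{t,\varphi}\rangle_t\ge2\langle M_{t,\varphi},F_\beta\rangle_t-\langle F_\beta,F_\beta\rangle_t.
\]
We average over $t$. We have $\langle M_{t,\varphi},F_\beta\rangle_t=\sum_x\varphi(x)\Tr(A_{t,x}F_\beta)$, and by Lemma~\ref{lm:channel}(b) its mean is $\E\,\beta(Y)\beta(Y')$. By Lemma~\ref{lm:wy} and Lemma~\ref{lm:channel}(c),
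\[
\E\,\langle F_\beta,F_\beta\rangle_\tau\le\Tr\big(\overline K^{1/2}F_\beta\,\overline K^{1/2}F_\beta\big)=\E\,\beta(Y)\beta(Y').
\]
Hence $\E\,\varphi(X)\varphi(\widetilde X)\ge\E\,\beta(Y)\beta(Y')$. The four variables $X$, $\widetilde X$, $T(Y)$ and $T(Y')$ have the same law. Therefore
\[
\E\big(\varphi(X)-\varphi(\widetilde X)\big)^2\le\E\big(\varphi(T(Y))-\varphi(T(Y'))\big)^2.
\]
By truncation and monotone convergence, this holds for unbounded $\varphi$ too. Summing over the coordinates $\varphi$ of the map $\Phi$ that represents $\psi$ gives (ii).

\medskip
\textbf{Proof of (iii).} Write $s_i=\Ent(\Gamma_i)$. The eigenvalues of $\Gamma_i^{\otimes n}$ form a product distribution. By the weak law of large numbers there is a sequence $\eta_n'\to0$ with the following two properties.
\begin{itemize}
\item For every $y$ we can write $K_y=K_y'+K_y''$ with positive $K_y',K_y''$, where $\|K_y'\|\le e^{-n(s_0-\eps/3)}$ and $\Tr K_y''\le\eta_n'$.
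\item There is a projection $\Pi$ of rank at most $e^{n(s_1+\eps/3)}$ with $\Tr(\overline K\,\Pi^\perp)\le\eta_n'$.
\end{itemize}
Since $K_y'$ is positive, $K_y'\le2\Pi K_y'\Pi+2\Pi^\perp K_y'\Pi^\perp$. So every operator $M$ with $0\le M\le1$ satisfies
\begin{equation}\label{eq:split}
\Tr(K_yM)\le\eta_n'+2e^{-n(s_0-\eps/3)}\Tr(\Pi M)+2\Tr(K_y\Pi^\perp).
\end{equation}
By construction, $\Pb(\widetilde X=X)=\E\Tr(K_YM_{\tau,X})$. Let $\mathcal E$ be the event that $\mu_\tau(X)\le e^{-n(I+\eps)}$. Then
\[
\E\big[1_{\mathcal E}\Tr(\Pi M_{\tau,X})\big]\le e^{-n(I+\eps)}\,\E\sum_x\Tr(\Pi M_{\tau,x})\le e^{-n(I+\eps)}\operatorname{rank}\Pi.
\]
We use \eqref{eq:split} on $\mathcal E$ and the trivial bound $1$ outside it. Since $s_1-s_0=I$,
\[
\Pb(\widetilde X=X)\le\Pb(\mathcal E^c)+3\eta_n'+2e^{-n\eps/3}.\qedhere
\]
\end{proof}

\subsection{Application to codes}

Let $\cA$ be $\Z$ or $\Z_m$. A code in $\cA^n$ is \emph{periodic} if it is a union of cosets of a subgroup of finite index. For $\cA=\Z_m$ every code is periodic, and its density is $|C|/m^n$.

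\begin{proposition}\label{pr:code}
Let $(\theta,I)$ be admissible and let $\eps>0$. There is a sequence $\eta_n\to0$, depending only on $(\theta,I)$ and $\eps$, for which the following holds. Let $\psi$ be a translation invariant kernel of negative type on $\cA^n$. Let $C\subseteq\cA^n$ be a periodic code of density $\Delta>0$ such that $\psi(c,c')\ge d$ for all distinct $c,c'\in C$. Let $T:\R^n\to\cA^n$ be measurable, and put $X=T(Y)$ and $f(x)=\Pb(X=x)$. Then
\[
\E\,\psi(T(Y),T(Y'))\ge d\,\Big(1-\Pb\big(f(X)>\Delta e^{-n(I+2\eps)}\big)-\eta_n\Big).
\]
\end{proposition}
\begin{proof}
Let $C$ be a union of $k$ cosets of a subgroup $\Lambda$ of index $\ell$, so that $\Delta=k/\ell$. Choose one of these $k$ cosets uniformly at random and independently of $Y$, and subtract it from $X+\Lambda$. Call the result $\tau\in\cA^n/\Lambda$. Then $\mu_t$ is supported on $t+C$, and
\[
\mu_t(x)=\frac{f(x)}{k\,\Pb(\tau=t)}\qquad(x\in t+C).
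\]
The values $t$ with $\Pb(\tau=t)<e^{-\eps n}/\ell$ have total probability at most $e^{-\eps n}$. For all other values, $\mu_t(x)\le e^{\eps n}f(x)/\Delta$. Hence
\[
\Pb\big(\mu_\tau(X)>e^{-n(I+\eps)}\big)\le\Pb\big(f(X)>\Delta e^{-n(I+2\eps)}\big)+e^{-\eps n}.
\]
Take $\widetilde X$ from Theorem~\ref{th:resample}. By (i), both $X$ and $\widetilde X$ lie in $\tau+C$, so $\E\,\psi(X,\widetilde X)\ge d\,\Pb(\widetilde X\ne X)$. Now apply (ii) and (iii).
\end{proof}

\section{Large radius}\label{sec:large}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Fix $\eps>0$. By Lemma~\ref{lm:pairs}(b), we can fix an admissible pair with
\begin{equation}\label{eq:choice}
(1-\theta)e^{2I}\le e^{1+2\eps}/\pi.
\end{equation}
We may assume that $C$ is periodic with an integer period and rational coordinates, and that $\Delta=\Delta(C)>0$. Then $C\subset h\Z^n$ for a sequence of values $h\to0$, and the density of $C$ in $h\Z^n$ is $\Delta h^n$. Put
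\[
s=\frac{e^{I+3\eps}}{\Delta^{1/n}\sqrt{2\pi e}},\qquad T_h(y)=h\lfloor sy/h\rfloor,
\]
where the rounding is done in each coordinate. We apply Proposition~\ref{pr:code} to $h\Z^n$, with the map $T_h$, the kernel $\psi(x,y)=\|x-y\|^p$, and $d^p$ in place of $d$. Then we let $h\to0$ with $n$ fixed.

Since $Y-Y'$ has the law of $\sqrt{2(1-\theta)}\,Y$,
\[
\E\,\psi(T_h(Y),T_h(Y'))\longrightarrow\big(s\sqrt{2(1-\theta)}\,\cM\big)^p.
\]
Let $f_h$ be the law of $T_h(Y)$. For every $y$,
\[
h^{-n}f_h(T_h(y))\longrightarrow s^{-n}(2\pi)^{-n/2}e^{-|y|^2/2},
\]
where $|y|$ is the Euclidean norm. By the choice of $s$, this limit is smaller than $\Delta e^{-n(I+2\eps)}$ as soon as $|y|^2>(1-2\eps)n$. We conclude that
\[
\big(s\sqrt{2(1-\theta)}\,\cM\big)^p\ge d^p(1-\eta_n''),\qquad \eta_n''=\Pb\big(|Y|^2\le(1-2\eps)n\big)+\eta_n.
\]
Here $\eta_n''\to0$, and $\eta_n''$ does not depend on the norm, on $p$ or on $C$. For large $n$ we take $p$-th roots and use \eqref{eq:choice} to get
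\[
d\,(1-\eta_n'')\le\frac{e^{3\eps}\cM}{\Delta^{1/n}}\sqrt{\frac{(1-\theta)e^{2I}}{\pi e}}\le\frac{e^{4\eps}\cM}{\pi\,\Delta^{1/n}}.
\]
As $\eps$ was arbitrary, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:lee}]
For the $\ell_1$-norm and $p=1$ we have $\cM=n\sqrt{2/\pi}$. So a subset of $\R^n$ with minimum $\ell_1$-distance $d$ has density at most
\[
\left(\frac{(\sqrt2+o(1))\,n}{\pi^{3/2}d}\right)^n.
\]
Taking $d=2r+1$ gives \eqref{eq:lee}. The unit cubes centred at the points of $S(n,r)$ lie in $(r+n/2)B_1^n$, and $\vol(B_1^n)=2^n/n!\le(2e/n)^n$. Hence $|S(n,r)|\le(e(2r+n)/n)^n$, which gives the bound for $r/n\to\infty$. Taking $d=2$ and multiplying by $\vol(B_1^n)$ gives the bound for $\delta(B_1^n)$.
\end{proof}

For $1\le p\le2$, let $\omega_p=2^{p/2}\,\Gamma(\frac{p+1}2)/\sqrt\pi$ be the $p$-th absolute moment of a standard Gaussian variable, and put
\[
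\kappa_p=\frac1\pi\,\Gamma\Big(1+\frac1p\Big)\,(e\,p\,\omega_p)^{1/p}.
\]
Then $\kappa_1=\kappa$, $\kappa_{3/2}=0.663\ldots$ and $\kappa_2=\sqrt{e/2\pi}=0.657\ldots$.

\begin{corollary}\label{co:lp}
Let $1\le p\le2$, and let $K$ be the unit ball of an $n$-dimensional subspace of $\ell_p^N$. Then $\delta(K)\le(\kappa_p+o(1))^n$ as $n\to\infty$, uniformly in $N$ and in the subspace.
\end{corollary}
\begin{proof}
The quantity $\delta(K)$ is a linear invariant. By a theorem of Lewis \cite{Lew}, we may assume that $K$ is the unit ball of a norm on $\R^n$ of the form $\|x\|^p=\sum_ic_i|u_i^Tx|^p$, where the $u_i$ are Euclidean unit vectors, $c_i>0$, and $\sum_ic_iu_iu_i^T$ is the identity matrix. Ball \cite{Ball} proved that every such norm satisfies $\vol(K)\le\vol(B_p^n)$. Moreover
\[
\vol(B_p^n)=\frac{(2\Gamma(1+1/p))^n}{\Gamma(1+n/p)}\le\Big(2\,\Gamma(1+1/p)\,(ep/n)^{1/p}\Big)^n.
\]
Since $\sum_ic_i=n$, we have $\cM=(n\omega_p)^{1/p}$. Apply Theorem~\ref{th:main} with $d=2$.
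\end{proof}

\begin{corollary}\label{co:simplex}
An $n$-dimensional simplex $\Sigma_n$ satisfies $\delta(\Sigma_n)\le(\kappa/2+o(1))^n$.
\end{corollary}
\begin{proof}
A set of translations packs $\Sigma_n$ if and only if it packs $K=\frac12(\Sigma_n-\Sigma_n)$. For the standard simplex, $K$ is the section of $B_1^{n+1}$ by the hyperplane $\sum_ix_i=0$, so Corollary~\ref{co:lp} applies with $p=1$. Finally $\vol(K)=2^{-n}\binom{2n}n\vol(\Sigma_n)$ by \cite{RS}.
\end{proof}

\begin{remark}
Lattice packings by Lee spheres can be read in terms of abelian Cayley graphs, as in \cite{ZZ}. Suppose that an abelian group has generators $g_1,\dots,g_n$ for which the sums $\sum_ix_ig_i$ with $x\in S(n,r)$ are all distinct. If $n\to\infty$ and $r/n\to\infty$, then Theorem~\ref{th:lee} shows that the order of the group eventually exceeds the abelian Cayley Moore bound $|S(n,r)|$ by a factor of more than $1.448^n$.
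\end{remark}

\section{Radius proportional to the dimension}\label{sec:linear}

Suppose that $r/n\to\lambda$ with $0<\lambda<\infty$. For $0<z<1$ we have $|S(n,r)|\le z^{-r}\big(\frac{1+z}{1-z}\big)^n$. Taking $z=(\sqrt{1+\lambda^2}-1)/\lambda$ in \eqref{eq:lee} gives $\delta(n,r)\le(\kappa(\lambda)+o(1))^n$, where
\[
\kappa(\lambda)=\frac{\lambda+\sqrt{1+\lambda^2}}{\sqrt2\,\pi^{3/2}\,\lambda}\left(\frac{1+\sqrt{1+\lambda^2}}{\lambda}\right)^{\lambda}.
\]
Table~\ref{tab} lists some values.

\begin{table}[h]
\centering
\begin{tabular}{|c|c|c|c|c|c|}
\hline
$\lambda$ & $1/2$ & $1$ & $2$ & $4$ & $\infty$\\
\hline
$\kappa(\lambda)$ & $0.8458$ & $0.7402$ & $0.7042$ & $0.6940$ & $0.6904$\\
\hline
\end{tabular}
\caption{Upper bounds for $\limsup\delta(n,r)^{1/n}$ when $r/n\to\lambda$, rounded up.}\label{tab}
\end{table}

For small $\lambda$, and for finite alphabets, a Gaussian profile is a poor choice. In these cases we use the freedom in the map $T$. Let $\cA$ be $\Z$ or $\Z_m$ with $m\ge2$. For $\alpha>0$, let $\Delta_n(\alpha)$ be the supremum of the densities of the codes in $\cA^n$ with minimum Lee distance at least $\alpha n$, and put
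\[
\rho(\alpha)=\liminf_{n\to\infty}\Big(-\frac1n\log\Delta_n(\alpha)\Big).
\]
This is the asymptotic redundancy. For probability distributions $P$ and $Q$ on $\cA$, let $H(P)$ be the Shannon entropy of $P$, and let $W(P,Q)=\sum_{x,y}P(x)Q(y)\,d_L(x,y)$. The Elias bound, in its entropy form, states that
\begin{equation}\label{eq:elias}
\rho(\alpha)\ge H^*(\alpha):=\max\{H(P):W(P,P)\le\alpha\}.
\end{equation}
The maximum is also attained when $\cA=\Z$. To see this, translate $P$ so that $0$ is a median. Then its first absolute moment is at most $\alpha$. The distributions satisfying this moment bound form a compact set, on which $H$ is continuous and $W(P,P)$ is lower semicontinuous. For $\cA=\Z$ and large $\alpha$, a discretized logistic distribution gives $e^{H^*(\alpha)}\ge(1+o(1))e^2\alpha/2$. This is the source of the constant $2/e$ mentioned in Section~\ref{sec:intro}.

If $\cA=\Z_m$ and $H^*(\alpha)=\log m$, then $\alpha$ lies in the Plotkin range and \eqref{eq:elias} is an equality. We show that it is never an equality otherwise. For $m\le4$ the Lee metric reduces to a Hamming metric, and this is already known \cite{MRRW,Aal}.

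\begin{theorem}\label{th:elias}
Let $\cA$ be $\Z$ or $\Z_m$, let $\alpha>0$, and let $(Y,Y')$ be one-dimensional.
\begin{enumerate}[label=(\alph*)]
\item Let $(\theta,I)$ be admissible. Let $T:\R\to\cA$ be a measurable map such that the law $P$ of $T(Y)$ has finite entropy and $\E\,d_L(T(Y),T(Y'))<\alpha$. Then $\rho(\alpha)\ge H(P)-I$.
\item If $\cA=\Z$, or if $\cA=\Z_m$ and $H^*(\alpha)<\log m$, then $\rho(\alpha)>H^*(\alpha)$.
\end{enumerate}
\end{theorem}
\begin{proof}
(a) Suppose not. Then for some $\eps>0$ and infinitely many $n$, there is a periodic code with minimum distance at least $\alpha n$ and density $\Delta\ge e^{-n(H(P)-I-3\eps)}$. Apply Proposition~\ref{pr:code} with $\psi=d_L$ and with $T$ acting on each coordinate. By the law of large numbers, with probability tending to $1$,
\[
f(X)\le e^{-n(H(P)-\eps)}\le\Delta e^{-n(I+2\eps)}.
\]
Hence $n\,\E\,d_L(T(Y),T(Y'))\ge(1-o(1))\alpha n$, a contradiction.

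(b) Let $P$ attain the maximum in \eqref{eq:elias}. Since $\alpha>0$, we have $H(P)>0$. So there are $\xi\in(0,1/4]$ and distinct $x_1,x_2\in\cA$ with $P(x_1),P(x_2)\ge2\xi$. By hypothesis there is a finitely supported distribution $Q$ with $H(Q)>H(P)$. For $0<t\le1/2$ put $P_t=(1-t)P+tQ$. Then
\[
H(P_t)\ge H(P)+c_1t,\qquad W(P_t,P_t)\le\alpha+c_2t,
\]
where $c_1=H(Q)-H(P)$ and $c_2=2W(P,Q)+W(Q,Q)$ are positive and finite.

Define $y_0>0$ by $\Pb(Y>y_0)=\xi$. Since $P_t(x_1),P_t(x_2)\ge\xi$, we can choose $T$ so that $T(Y)$ has the law $P_t$, with $T=x_1$ on $(y_0,\infty)$, with $T=x_2$ on $(-\infty,-y_0)$, and with $T$ even on $[-y_0,y_0]$. Write $d_L(x,y)=\|\Phi(x)-\Phi(y)\|^2$. The function $\Phi\circ T$ is square integrable for the Gaussian measure. Let $\Phi_k$ be its coefficients in the orthonormal Hermite polynomials. Then
\[
\E\,d_L(T(Y),T(Y'))=2\sum_{k\ge1}(1-\theta^k)\|\Phi_k\|^2\le W(P_t,P_t)-2\theta\|\Phi_1\|^2.
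\]
By the choice of $T$,
\[
\Phi_1=\E\big[Y\Phi(T(Y))\big]=c_0\big(\Phi(x_1)-\Phi(x_2)\big),\qquad c_0=\frac{e^{-y_0^2/2}}{\sqrt{2\pi}},
\]
and so $\|\Phi_1\|^2\ge c_0^2$. For small $\theta$ take $t=c_0^2\theta/c_2$. Then the expected distance is at most $\alpha-c_0^2\theta<\alpha$. By part (a) and Lemma~\ref{lm:pairs}(a),
\[
\rho(\alpha)\ge H^*(\alpha)+\frac{c_0^2c_1}{c_2}\,\theta-O\big(\theta^2\log(1/\theta)\big).
\]
This exceeds $H^*(\alpha)$ once $\theta$ is small enough.
\end{proof}

\section{Concluding remarks}\label{sec:conclusion}

We have shown that large Lee spheres and cross-polytopes fill at most a proportion $(0.6904+o(1))^n$ of the space in any translative packing. The only properties of the distance that enter the proof are its negative type and its Gaussian mean. This is why the same argument covers subspaces of $\ell_p$ for $p\le2$, simplices, and Lee codes over finite alphabets.

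By Lemma~\ref{lm:pairs}(b), no other choice of the rational function $R$ improves Theorem~\ref{th:main}. For $p=2$ its constant is the limit of linear programming, according to \cite{OA}. For $p=1$ we do not claim that $\kappa$ is optimal, even within the present method. The best distribution in the classical Elias argument is logistic rather than Gaussian, and it would be interesting to find the operator analogue of this fact.

Our estimates carry a factor $e^{o(n)}$, so they say nothing when $r=o(n)$. In particular, we do not know whether there is a fixed $r\ge2$ for which $\delta(n,r)$ stays bounded away from $1$ as $n\to\infty$.

\begin{thebibliography}{99}
\bibitem{Aal} M. Aaltonen, A new upper bound on nonbinary block codes, Discrete Math. 83 (1990).
\bibitem{AG} O. Alrabiah, V. Guruswami, Binary code rate bounds via classical--quantum channels, preprint, 2026.
\bibitem{Ast} J. Astola, On the asymptotic behaviour of Lee-codes, Discrete Appl. Math. 8 (1984).
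\bibitem{Ball} K. Ball, Volume ratios and a reverse isoperimetric inequality, J. London Math. Soc. (2) 44 (1991).
\bibitem{Ber} E. R. Berlekamp, Algebraic Coding Theory, McGraw-Hill, 1968.
\bibitem{CHL1} B. Chen, J. Huang, G. Luo, The Golomb--Welch conjecture for lattice tilings, arXiv:2610.33983.
\bibitem{CHL2} B. Chen, J. Huang, G. Luo, The Golomb--Welch conjecture for arbitrary centre sets, arXiv:2610.34291.
\bibitem{CE} H. Cohn, N. Elkies, New upper bounds on sphere packings I, Ann. of Math. 157 (2003).
\bibitem{FFV} G. Fejes T\'oth, F. Fodor, V. V\'igh, The packing density of the $n$-dimensional cross-polytope, Discrete Comput. Geom. 54 (2015).
\bibitem{GW} S. W. Golomb, L. R. Welch, Perfect codes in the Lee metric and the packing of polyominoes, SIAM J. Appl. Math. 18 (1970).
\bibitem{HW} P. Hausladen, W. K. Wootters, A `pretty good' measurement for distinguishing quantum states, J. Modern Opt. 41 (1994).
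\bibitem{HK} P. Horak, D. Kim, 50 years of the Golomb--Welch conjecture, IEEE Trans. Inform. Theory 64 (2018).
\bibitem{KL} G. A. Kabatiansky, V. I. Levenshtein, Bounds for packings on a sphere and in space, Problems Inform. Transmission 14 (1978).
\bibitem{Lep} T. Lepist\"o, A modification of the Elias-bound and nonexistence theorems for perfect codes in the Lee-metric, Inform. and Control 49 (1981).
\bibitem{LZ} K. H. Leung, Y. Zhou, No lattice tiling of $\Z^n$ by Lee sphere of radius 2, J. Combin. Theory Ser. A 171 (2020).
\bibitem{Lew} D. R. Lewis, Finite dimensional subspaces of $L_p$, Studia Math. 63 (1978).
\bibitem{Lieb} E. H. Lieb, Convex trace functions and the Wigner--Yanase--Dyson conjecture, Adv. Math. 11 (1973).
\bibitem{MRRW} R. J. McEliece, E. R. Rodemich, H. Rumsey, L. R. Welch, New upper bounds on the rate of a code via the Delsarte--MacWilliams inequalities, IEEE Trans. Inform. Theory 23 (1977).
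\bibitem{OA} OpenAI, Ten advances in mathematics and theoretical computer science, preprint, 2026.
\bibitem{Pir} P. Piret, Bounds for codes over the unit circle, IEEE Trans. Inform. Theory 32 (1986).
\bibitem{Post} K. A. Post, Nonexistence theorems on perfect Lee codes over large alphabets, Inform. and Control 29 (1975).
\bibitem{Ran} R. A. Rankin, On sums of powers of linear forms I, Ann. of Math. 50 (1949).
\bibitem{RS} C. A. Rogers, G. C. Shephard, The difference body of a convex body, Arch. Math. 8 (1957).
\bibitem{SSSZ} A. Sah, M. Sawhney, D. Stoner, Y. Zhao, Exponential improvements for superball packing upper bounds, Adv. Math. 365 (2020).
\bibitem{Sch} I. J. Schoenberg, Metric spaces and positive definite functions, Trans. Amer. Math. Soc. 44 (1938).
\bibitem{WY} E. P. Wigner, M. M. Yanase, Information contents of distributions, Proc. Nat. Acad. Sci. U.S.A. 49 (1963).
\bibitem{Win} A. Winter, Coding theorem and strong converse for quantum channels, IEEE Trans. Inform. Theory 45 (1999).
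\bibitem{ZZ} T. Zhang, Y. Zhou, On the nonexistence of lattice tilings of $\Z^n$ by Lee spheres, J. Combin. Theory Ser. A 165 (2019); arXiv:1802.04608.
\end{thebibliography}

\end{document}
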